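\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{ass}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Undamped semilinear waves on compact surfaces]
{Failure of stabilization and of Holmgren's theorem for the semilinear
wave equation on compact surfaces with locally distributed damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation
\[
u_{tt}-\Delta_{\M}u+f(u)+a(x)\,g(u_t)=0\quad\text{on }\M\times\,]0,\infty[,
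\]
where $\M$ is a compact surface without boundary and $f$ is odd, real
analytic and not linear, for instance $f(u)=u^3$. For the linear equation,
any nonzero damping makes the energy of every solution tend to zero. We prove
that this is false for each such $f$: there are smooth surfaces
$\M\subset\R^3$, of any genus, carrying a smooth time-periodic solution
supported in an arbitrarily thin band. It loses no energy even if the damping
acts on the whole complement of the band.

We also prove that, on every compact manifold of dimension at least two, each
neighborhood of a finite light ray without conjugate points contains the
support of a nonzero smooth solution of $u_{tt}-\Delta_\M u+f(u)=0$. In
particular, Holmgren's uniqueness theorem fails for the cubic wave equation in
Minkowski space, across every timelike hyperplane.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a smooth compact connected Riemannian surface without boundary,
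with tangential gradient $\nabla_T$ and Laplace--Beltrami operator
$\Delta_\M$. We are interested in the long time behavior of the problem
\begin{equation}\label{problem}
\left\{
\begin{array}{ll}
u_{tt}-\Delta_\M u+f(u)+a(x)\,g(u_t)=0 & \text{on }\M\times\,]0,\infty[,
\smallskip\\
u(0)=u^0,\quad u_t(0)=u^1 & \text{on }\M,
\end{array}
\right.
\end{equation}
where the feedback $g$ is monotone and $a\geq a_0>0$ on a nonempty open set
$\M_*$. The models for $f$ are $u^3$ and $u+u^3$.

When the equation is linear, the position of $\M_*$ affects only the speed of
decay. The energy of every solution tends to zero, whatever $\M_*$ may be
(Dafermos \cite{Daf}), at least logarithmically for regular data (Lebeau
\cite{Leb}). The decay is exponential under the {\em geometric control
condition} of Rauch and Taylor \cite{RT} and Bardos, Lebeau and Rauch
\cite{BLR}, which asks that all geodesics of some fixed length meet $\M_*$.
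For $f=0$ and nonlinear $g$, Cavalcanti, Domingos Cavalcanti, Fukuoka and
Soriano \cite{CDFS} obtained uniform decay rates on surfaces whose undamped
parts are nearly umbilical, and in \cite{CDFS2} they treated general surfaces
with a well placed damping region of small area. It is pointed out in
\cite{CDFS} that the method should extend to superlinear $f$. One step of that
method is a {\em unique continuation property}: a solution whose velocity
vanishes on $\M_*$ during a long time is at rest. For linear waves this needs
no hypothesis on $\M_*$, by Holmgren's theorem and its extension to smooth
metrics (see Tataru \cite{Tat}).

For semilinear waves, unique continuation has been the main obstacle. Zuazua
\cite{Zua} and Dehman, Lebeau and Zuazua \cite{DLZ} proved stabilization in
geometries where Carleman estimates provide it. Joly and Laurent \cite{JL1}
showed that the geometric control condition is enough when $f$ is analytic,
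and Laurent and Loyola \cite{LL} then proved unique continuation in the time
given by that condition. Without geometric control, Joly and Laurent
\cite{JL2} obtained stabilization when the trapping is so weak that the linear
decay rate is integrable. They single out as fundamental the question of
whether a solution with constant energy can move.

The known counterexamples concern other equations. Those of Alinhac and
Baouendi \cite{AB} and of Colombini, Jannelli and Spagnolo \cite{CJS}, and the
recent one of Liao, L\"u and Zhang \cite{LLZ}, are linear, with a potential
depending on space and time which is constructed for the purpose. M\'etivier
\cite{Met} (see also H\"ormander \cite{Hor}) showed that Holmgren's theorem
fails for certain analytic nonlinear problems. As observed in \cite{LL}, these
are not wave equations. Two questions therefore remain. {\em Does a damping
acting on an arbitrary open set stabilize the defocusing cubic wave equation?}
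And {\em does Holmgren's theorem hold for this equation?}

Our purpose is to show that both answers are negative, for every odd analytic
$f$ which is not linear. First, we construct surfaces on which a smooth wave
rotates forever inside a thin band and vanishes identically outside it.
Second, on an arbitrary manifold and during a finite time, we construct smooth
solutions confined to a thin tube around a light ray without conjugate points.
This gives a converse to the theorem of Laurent and Loyola.

The two proofs share one mechanism. A linear wave always has a tail. We cancel
it by the mean value of $f(w)$, where $w$ is a resonant combination of much
faster waves living in a thin layer at the edge of the support. The tail of
$w$ is far smaller and is cancelled in the next layer, and so on. Accumulating
layers with growing frequencies are classical in linear non-uniqueness
\cite{Pli,AB,CJS}. The cancellation of an error by the mean of fast
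oscillations comes from convex integration \cite{Nash,DS}, which Qu and Zhang
\cite{QZ} have applied to rough solutions of a semilinear wave equation. We
also borrow from resonant geometric optics \cite{JMR}, from Coron's return
method \cite{Cor}, and from the construction of breathers in media designed to
place the harmonics in spectral gaps \cite{BCLS}. The new difficulty is that
$f$ is prescribed, so that no free potential is available to absorb the
errors.

Section 2 fixes the hypotheses and the notation, Section 3 presents the
results, and Section 4 contains the proofs.

\section{Statement of Problem}

All solutions are real valued. The following hypotheses are in force
throughout.

\begin{ass}\label{ass:f}
The function $f:\R\to\R$ is real analytic, odd and not linear.
\end{ass}

Thus there are $b\in\R$, $c\neq0$ and an odd integer $p\geq3$ such that
\begin{equation}\label{f}
f(s)=bs+F(s),\qquad F(s)=cs^p+O(s^{p+2})\quad\text{as }s\to0 .
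\end{equation}
We put $q=p-1$.

\begin{ass}\label{ass:g}
The function $a\in L^\infty(\M)$ is nonnegative, and $g$ is continuous and
nondecreasing with $g(0)=0$.
\end{ass}

Only smooth solutions will occur. Their energy
\[
E(t)=\int_\M\Big[\frac12|u_t|^2+\frac12|\nabla_Tu|^2+\int_0^uf(s)\,ds\Big]d\M
\]
satisfies
\begin{equation}\label{energy}
E(t_2)-E(t_1)=-\int_{t_1}^{t_2}\!\!\int_\M a(x)\,g(u_t)\,u_t\,d\M\,dt .
\end{equation}
Write $\Box=\partial_t^2-\Delta_\M$. A solution of
\begin{equation}\label{nlw}
\Box u+f(u)=0
\end{equation}
whose support lies in the region where $a=0$ also solves \eqref{problem}, with
constant energy. We look for such solutions.

Let $\T=\R/2\pi\mathbb Z$. Given a smooth function $\gamma=\gamma(y)\geq0$ and
$\varepsilon>0$, we denote by $\mathcal B_{\gamma,\varepsilon}$ the band
$]-\varepsilon,\varepsilon[\,\times\T$ with the metric
$(1+\gamma(y))(dy^2+d\theta^2)$. On this band the rotating wave
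$u=U(y,\theta-t)$ solves \eqref{nlw} if and only if
\begin{equation}\label{profile}
U_{yy}=\gamma(y)\,U_{\theta\theta}+(1+\gamma(y))\,f(U).
\end{equation}

\section{Main Results}

\begin{theorem}\label{th1}
For every $\varepsilon>0$ and $N\in\mathbb N$ there exist
$0\leq\gamma\in C_0^\infty(]-\varepsilon,\varepsilon[)$ and a solution
$U\in C_0^\infty(]-\varepsilon,\varepsilon[\,\times\T)$ of \eqref{profile}
such that
\[
U_\theta\not\equiv0,\qquad \|\gamma\|_{C^N}+\|U\|_{C^N}\leq\varepsilon .
\]
Consequently, if $\M$ contains an open set isometric to
$\mathcal B_{\gamma,\varepsilon}$ on which $a=0$, then $u=U(y,\theta-t)$,
extended by zero, is a smooth nonstationary time-periodic solution of
\eqref{problem}, and $E(t)=E(0)$ for all $t$.
\end{theorem}

\begin{remark}\rm
The band is the surface of revolution with radius $R=\sqrt{1+\gamma}$ and
height $\int(R^2-R'^2)^{1/2}dy$. Near its ends it is a round cylinder, so it
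can be completed to a compact surface in $\R^3$ of any genus. One may also
take for $\M$ an arbitrarily small smooth perturbation of a flat torus. The
damping can be effective on all of $\M$ except a set of arbitrarily small
area. If $sf(s)\geq0$, then $E(0)>0$. Hence, among odd analytic defocusing
nonlinearities, only the linear ones are stabilized by every nonzero damping
$a(x)u_t$ on every surface, even if one considers only small smooth data.
\end{remark}

In the second theorem the metric is given in advance.

\begin{theorem}\label{th2}
Let $d\geq2$ and $T>0$.

{\rm(i)} Let $\M$ be a smooth compact Riemannian manifold of dimension $d$
without boundary, and let $x:[0,T]\to\M$ be a unit speed geodesic without
conjugate points. Every neighborhood of $\{(t,x(t));\,0\leq t\leq T\}$ in
$[0,T]\times\M$ contains the support of a nonzero solution
$u\in C^\infty([0,T]\times\M)$ of \eqref{nlw}.

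{\rm(ii)} For every $r>0$ there is a solution
$u\in C^\infty([0,T]\times\R^d)$ of \eqref{nlw}, for the Euclidean metric,
whose support is contained in the tube
\[
(x_1-t)^2+x_2^2+\dots+x_d^2\leq r^2
\]
and contains all the points where equality holds.
\end{theorem}

The hyperplane $x_2=r$ touches this tube along a ray. Poincar\'e invariance
thus gives the failure of Holmgren's theorem.

\begin{corollary}
Let $\Sigma$ be a timelike hyperplane of $\R^{1+d}$, $d\geq2$, and let
$X\in\Sigma$. Near $X$ there is a smooth solution of
$u_{tt}-\Delta u+f(u)=0$ which vanishes on one side of $\Sigma$ and has $X$ in
its support.
\end{corollary}

\begin{remark}\rm
Let $f(u)=u+u^3$, and let $\M$ be a surface without conjugate points, for
example a flat torus or a hyperbolic surface. If every unit speed geodesic
meets $\M_*$ at some time in $]0,T[$, then a finite energy solution of
\eqref{nlw} with $u_t=0$ on $[0,T]\times\M_*$ is zero \cite{LL}. By Theorem
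\ref{th2}, this conclusion is false as soon as one geodesic of length $T$
misses $\overline{\M_*}$. Apart from grazing rays, the geometric control
condition is therefore {\em necessary and sufficient} for unique continuation
in time $T$. For the linear equation, on the contrary,
$T>2\max_x\operatorname{dist}(x,\M_*)$ is always enough.
\end{remark}

\section{Proof of Main Results}

\subsection{Preliminaries}

Until the end of Subsection \ref{sec:end1} we regard \eqref{profile} as an
evolution equation in $y$, for functions which are even in $\theta$. The
letter $C$ denotes constants depending only on $f$. For $\lambda\geq1$ set
\[
|v|_\lambda=\sum_{\sigma\in\mathbb Z}|\hat v(\sigma)|\,e^{|\sigma|/\lambda},
\qquad
\|(v_0,v_1)\|_\lambda=|v_0|_\lambda+|\partial_\theta v_0|_\lambda+|v_1|_\lambda .
\]
These norms decrease when $\lambda$ increases, and $|\cdot|_\lambda$ is an
algebra norm. We write $U[y]=(U(y,\cdot),U_y(y,\cdot))$ and, for $\gamma>0$ on
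a compact interval $I$,
\[
\mathcal V(\gamma,I)=\int_I\frac{|\gamma'|}{\gamma}\,dy+\max_I|\log\gamma| .
\]

\begin{lemma}\label{stab}
There are $\varepsilon_0,C_0>0$, depending only on $f$, with the following
property. Let $|I|\leq1$, let $\gamma$ be smooth with $0<\gamma\leq1$ on $I$,
and let $\tilde U$ solve \eqref{profile} on $I$ with an additional source $G$,
with $\sup_I\|\tilde U[y]\|_\lambda\leq\varepsilon_0$. If $y_0\in I$ and
\[
\Theta:=C_0\,e^{\mathcal V(\gamma,I)}
\Big(\|X-\tilde U[y_0]\|_\lambda+\sup_I|G|_\lambda\Big)\leq\varepsilon_0,
\]
then the solution of \eqref{profile} with $U[y_0]=X$ exists on $I$, and
$\sup_I\|U[y]-\tilde U[y]\|_\lambda\leq\Theta$.
\end{lemma}

\begin{proof}
If $w_\sigma''+\gamma\sigma^2w_\sigma=r_\sigma$, the quantity
$e_\sigma=(|w_\sigma'|^2+(1+\gamma\sigma^2)|w_\sigma|^2)^{1/2}$ satisfies
\[
|e_\sigma'|\leq\tfrac12\big(1+|\gamma'|/\gamma\big)e_\sigma+|r_\sigma| .
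\]
The sum $\mathbf e=\sum e_\sigma e^{|\sigma|/\lambda}$ verifies
$\mathbf e\leq\|w[y]\|_\lambda\leq3(\min\gamma)^{-1/2}\mathbf e$. Since $f$ is
analytic, it is Lipschitz for $|\cdot|_\lambda$ on a ball of radius
$3\varepsilon_0$, uniformly in $\lambda$. Local existence follows from
Duhamel's formula. Gronwall's lemma applied to $w=U-\tilde U$ gives the
estimate, which in turn keeps $U$ in that ball on the whole of $I$.
\end{proof}

\subsection{Two identities}

The first identity describes how two fast oscillations produce a slow one:
\begin{equation}\label{mean}
\frac1{2\pi}\int_\T\big(A_1\cos\phi+A_2\cos(q\phi+\omega)\big)^p\,d\phi
=p\,2^{-q}A_1^qA_2\cos\omega .
\end{equation}
Indeed, $\cos^{p-l}\phi\,\cos^l(q\phi+\omega)$ contains the harmonics
$k_1+qk_2$ with $|k_1|\leq p-l$, $|k_2|\leq l$ and $k_1+k_2$ odd. Such a
harmonic can vanish only if $l=|k_2|=1$ and $|k_1|=q$.

The second concerns a string with two beads, which will carry these two
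oscillations:
\begin{equation}\label{cell}
-\varphi''=\nu\,(\beta_1\delta_1+\beta_2\delta_2)\,\varphi\ \text{ on }]0,3[,
\qquad\varphi(0)=\varphi(3)=0 .
\end{equation}
Its eigenvalues solve $(2-\nu\beta_1)(2-\nu\beta_2)=1$. Its eigenfunctions are
piecewise affine, with $\varphi(1)=1$ and $\varphi(2)=2-\nu\beta_1$. The
eigenvalues are $\tau$ and $\tau'$ exactly when $\beta_1,\beta_2$ are the
roots of
\begin{equation}\label{masses}
\beta^2-\frac32\Big(\frac1\tau+\frac1{\tau'}\Big)\beta+\frac3{\tau\tau'} .
\end{equation}
For $(\tau,\tau')=(1,q^2)$ this polynomial is positive at $0$ and $3/2$ and
negative at $5/4$. So we can take $0<\beta_2<5/4<\beta_1<3/2$. Let
$\varphi_1$ and $\varphi_2$ be the eigenfunctions associated with $1$ and
$q^2$, extended by zero.

\begin{lemma}\label{Gamma}
The number $\Gamma=\int\varphi_1^q\varphi_2\,ds$ is not zero.
\end{lemma}

\begin{proof}
We have $x:=\varphi_1(2)\in\,]\frac12,\frac34[$ and
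$x':=-\varphi_2(2)>\frac54q^2-2$. Integration on the three unit intervals
gives
\[
(q+1)(q+2)\Gamma=\Big[q+1+\sum_{i=0}^q(q+1-i)x^i\Big]
-x'\Big[(q+1)x^q+\sum_{i=0}^q(i+1)x^i\Big].
\]
If $q=2$, the first bracket is less than $9$, while the second bracket and
$x'$ both exceed $3$. If $q\geq4$, the first bracket is less than
$5(q+1)<2x'$ and the second exceeds $2$. Hence $\Gamma<0$.
\end{proof}

\subsection{Cancellation of the Cauchy data}

The next proposition is the basic step. It turns small data of frequency $\mu$
into much smaller data of higher frequency.

\begin{proposition}\label{step1}
There is $B=B(f)$ such that for every integer $\mu\geq B$ one can find
$\delta(\mu)\in[\mu^{-B},\mu^{-1}]$ with the following property. Let
$I=[0,\delta(\mu)]$, let $\Lambda\geq\mu^B$ be an integer, let
$0<m\leq\Lambda^{-4}$, and let $\gamma_0\in C^\infty(I)$ and $X=(X_0,X_1)$
satisfy
\[
0<\gamma_0\leq\Lambda^{-4},\qquad\mathcal V(\gamma_0,I)\leq\mu,\qquad
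\|X\|_\mu\leq m^{p+1}.
\]
Then there are $0\leq\gamma_1\in C_0^\infty(]0,\delta(\mu)[)$ and a solution
$U$ of \eqref{profile} on $I$, with $\gamma=\gamma_0+\gamma_1$, such that
\begin{gather}
|\gamma_1^{(j)}|\leq C_j\,\mu^{B(j+1)}\Lambda^{-2}\quad(j\geq0),\qquad
\gamma\leq\Lambda^{-1},\qquad\mathcal V(\gamma,I)\leq\mu^5,\label{a}\\
\sup_I\|U[y]\|_{\Lambda^2}\leq m^{1/2},\qquad
\|U[0]-X\|_{\Lambda^2}+\|U[\delta(\mu)]\|_{\Lambda^2}\leq e^{-\mu}.\label{b}
\end{gather}
\end{proposition}

\begin{proof}
Put $M=\mu^3$, $J=3(M+1)$, $P=5J$ and
\[
K=P^3,\qquad\eta=P^{-10},\qquad H=P^{40},\qquad h=P^{-400},\qquad
\delta(\mu)=Ph .
\]
We take $B$ so large that $\mu$ is large and that $\Lambda$ exceeds each of
the fixed powers of $P$ which occur below. We use the variable
$s=y/h\in[0,P]$.

\smallskip
\noindent{\em Step 1. The coefficient.}
For $1\leq j\leq J$ let
\[
s_j=J+3(j-1),\qquad n_j=J+j,\qquad\sigma_j=\lfloor(j-1)/3\rfloor .
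\]
The points $s_j+1$ and $s_j+2$ are called {\em light}, and the other integers
of $]0,P[$ are called {\em heavy}. The cell $[s_j,s_j+3]$ will act on the
Fourier mode $\sigma_j$; there are three cells for each of the modes
$0,\dots,M$. The $2J$ integers $n_j,qn_j$ are distinct, and we call their set
$\mathcal N$.

Let $\tau=(\tau_n)_{n\in\mathcal N}$ be parameters with
$|\tau_n-n^2|\leq\eta$. Put $\beta_i=H$ at the heavy points. Let
$\beta_{s_j+1}>\beta_{s_j+2}$ be the roots of \eqref{masses} for the pair
$(\tau_{n_j},\tau_{qn_j})$. By scaling and continuity they belong to $]0,1[$.
Fix $0\leq\chi\in C_0^\infty(]-1,1[)$, with integral one and monotone on each
side of $0$, and define
\[
\alpha(s)=\sum_{i=1}^{P-1}\frac{\beta_i}h\,\chi\Big(\frac{s-i}h\Big),
\qquad\gamma_1(y)=\frac{\alpha(y/h)}{h^2\Lambda^2}.
\]
Then $|\gamma_1^{(j)}|\leq C_jHh^{-3-2j}\Lambda^{-2}$. Since
$\gamma_0\geq e^{-\mu}$, each bump adds at most $2\log(1+e^\mu)$ to
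$\mathcal V$. So \eqref{a} holds for all $\tau$.

\smallskip
\noindent{\em Step 2. The spectrum.}
We claim that the problem
\begin{equation}\label{SL}
-\Phi''+h^2b\,\Phi=\nu\,\alpha\,\Phi,\qquad\Phi(0)=\Phi(P)=0,
\end{equation}
has eigenpairs $(\nu_n,\Phi_n)$, $n\in\mathcal N$, continuous in $\tau$, with
\begin{equation}\label{spec}
|\nu_n-\tau_n|\leq\frac\eta2,\qquad
|\Phi_{n_j}-\varphi_1(\cdot-s_j)|+|\Phi_{qn_j}-\varphi_2(\cdot-s_j)|\leq C\eta,
\end{equation}
and that its other eigenvalues lie outside $[1/8,8K^2]$.

Give $\mathcal H=H_0^1(0,P)$ the scalar product $(v,w)=\int v'w'$, so that
$|v|\leq P^{1/2}\|v\|$. Let $\mathsf S$, $\mathsf T$, $\mathsf T_1$,
$\mathsf T_2$ be the operators on $\mathcal H$ associated with the forms
\[
(v,w)+h^2b\int vw,\qquad\int\alpha vw,\qquad
\sum_{i\ \rm heavy}v(i)w(i),\qquad\sum_{i\ \rm light}\beta_iv(i)w(i).
\]
We have $\|\mathsf S-I\|\leq Ch^2P^2$, $\|\mathsf T\|\leq HP^2$,
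$\|\mathsf T_2\|\leq P^2$ and
$\|\mathsf T-H\mathsf T_1-\mathsf T_2\|\leq CHP^2h^{1/2}$. Let $\mathsf E$ be
the orthogonal projection onto the functions vanishing at the heavy points.
The function $v-\mathsf Ev$ is the piecewise affine interpolant of $v$ at
those points, whence $\|v-\mathsf Ev\|^2\leq4(\mathsf T_1v,v)$. Thus, if
$(I+H\mathsf T_1+\mathsf T_2)v=w$,
\[
\|v-\mathsf Ev\|\leq2H^{-1/2}\|w\|,\qquad
(I+\mathsf E\mathsf T_2\mathsf E)\mathsf Ev
=\mathsf Ew-\mathsf E\mathsf T_2(v-\mathsf Ev).
\]
It follows that the self-adjoint operators
\[
\mathsf G=(I+\mathsf S^{-1/2}\mathsf T\mathsf S^{-1/2})^{-1},\qquad
\mathsf G_0=(I+\mathsf E\mathsf T_2\mathsf E)^{-1}\mathsf E
\]
satisfy $\|\mathsf G-\mathsf G_0\|\leq CP^2H^{-1/2}\leq P^{-17}$.

The spectrum of $\mathsf G_0$ consists of $0$, $1$ and the simple eigenvalues
$\tau_n/(1+\tau_n)$, whose eigenfunctions are those of \eqref{cell} in the
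separate cells. These points are at mutual distance at least $C^{-1}P^{-3}$.
So the spectrum of $\mathsf G$ lies within $P^{-17}$ of them, and the
corresponding spectral projections of $\mathsf G$ and $\mathsf G_0$ differ by
at most $CP^{-14}$. Now \eqref{SL} means that $\mathsf S^{1/2}\Phi$ is an
eigenvector of $\mathsf G$ with eigenvalue $\nu/(1+\nu)$. We define
$\mathsf S^{1/2}\Phi_n$ as the spectral projection of the cell eigenfunction,
and the claim follows.

\smallskip
\noindent{\em Step 3. A truncated problem with two phases.}
Consider sums
\[
\U(s,\theta,\phi)=\sum\U_{\sigma,n}(s)\,e^{i(\sigma\theta+n\phi)},\qquad
\U_{-\sigma,-n}=\U_{\sigma,n}\in\R,
\]
with the algebra norm
$|\U(s)|_*=\sum|\U_{\sigma,n}(s)|e^{|\sigma|/\mu+|n|/J}$, and put
$\|\U\|_*=\sup_s|\U(s)|_*$. A bar denotes the mean in $\phi$, and $\Pi$ is the
truncation to $|\sigma|,|n|\leq K$. We seek $\tau$ and $\U=\Pi\U$ such that
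\begin{equation}\label{two}
\U''=h^2\gamma\,(\partial_\theta+\Lambda\partial_\phi)^2\U
+h^2(1+\gamma)\,\Pi f(\U),
\end{equation}
and such that $V=\overline\U$ and $\W=\U-V$ satisfy
\begin{equation}\label{bc}
\begin{gathered}
\W(0)=\W(P)=0,\qquad V(0)=\Pi X_0,\qquad V'(0)=h\,\Pi X_1,\\
V_\sigma(P)=V_\sigma'(P)=0\quad\text{for }0\leq\sigma\leq M .
\end{gathered}
\end{equation}

For $n\geq1$ put $\kappa=n+\sigma/\Lambda\in[\frac12,2K]$. Different pairs
$(\sigma,n)$ give different values of $\kappa$. The corresponding component of
\eqref{two} reads
\begin{equation}\label{high}
(-\partial_s^2+h^2b-\kappa^2\alpha)\,\U_{\sigma,n}=\mathcal G_{\sigma,n},
\end{equation}
where $\mathcal G$ is the part of mean zero of
\[
-h^2\big[\gamma_0(\partial_\theta+\Lambda\partial_\phi)^2\U+b\gamma\,\U
+(1+\gamma)\Pi(F(\U)-F(V))\big].
\]
If $\|\U\|_*\leq Cm$, then
\begin{equation}\label{G}
|\mathcal G(s)|_*\leq\Lambda^{-7/4}|\W(s)|_*\leq C\Lambda^{-7/4}m .
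\end{equation}

Set $\sigma(n_j)=0$, $\sigma(qn_j)=\sigma_j$ and $\kappa_n=n+\sigma(n)/\Lambda$
for $n\in\mathcal N$. These are the modes that we want to be resonant. With
the scalar product $[v,w]=(\mathsf Sv,w)$, equation \eqref{high} becomes
\[
(I-\kappa^2\mathsf S^{-1}\mathsf T)\,\U_{\sigma,n}=w,\qquad\text{where }
[w,v]=\int\mathcal G_{\sigma,n}v\ \text{ for }v\in\mathcal H .
\]
By Step 2, the operator on the left has an inverse of norm at most $2$ on the
$[\cdot,\cdot]$-orthogonal complement of the $\Phi_l$, $l\in\mathcal N$. On
$\Phi_l$ the inverse would be the factor $\nu_l/(\nu_l-\kappa^2)$. Given
numbers $|z_l|\leq\Lambda^{-3/2}$, we replace this factor by
\[
\frac{\nu_l}{\kappa_l^2+z_l-\kappa^2}\ \text{ if }\kappa\neq\kappa_l,
\qquad 0\ \text{ if }\kappa=\kappa_l,
\]
and denote the resulting function by $R_\kappa\mathcal G_{\sigma,n}$. Since
$\kappa-\kappa_l\in\Lambda^{-1}\mathbb Z$, the norm of $R_\kappa$ from $L^1$
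to $\mathcal H\cap L^\infty$ is at most $CP^3\Lambda$.

We look for $\U=\U^0+W+V$, where $W$ has mean zero and
\[
\U^0=m\sum_{j=1}^J\Big[\Phi_{n_j}(s)\cos(n_j\phi)
+\xi_je^{-\sigma_j/\mu}\,\Phi_{qn_j}(s)\cos(qn_j\phi+\sigma_j\theta)\Big],
\]
\[
(\xi_{3\sigma+1},\xi_{3\sigma+2},\xi_{3\sigma+3})
=(1+\zeta_{\sigma,1},\,-2+\zeta_{\sigma,2},\,1),\qquad0\leq\sigma\leq M .
\]
Thus $\U^0_{\sigma(n),n}=A_n\Phi_n$ with
$|A_n|\geq\frac m4e^{-\sigma(n)/\mu}$. The unknowns $(\tau,z,\zeta,W,V)$,
where $W=\Pi W$ and $V=\Pi V$ have continuous coefficients, range over the
closed convex set
\begin{equation}\label{box}
\begin{gathered}
|\tau_n-n^2|\leq\eta,\qquad|z_n|\leq\Lambda^{-3/2},\qquad
|\zeta_{\sigma,i}|\leq\tfrac12,\\
\|W\|_*\leq\eta m,\qquad\|V\|_*\leq P^3h^2m^p .
\end{gathered}
\end{equation}

By \eqref{spec}, $\U$ is within $CP\eta m$ of the function obtained from
$\U^0$ by replacing the $\Phi_n$ with the translates of $\varphi_1$ and
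$\varphi_2$. In that function different cells do not overlap. Hence
$\|\U\|_*\leq Cm$. Moreover, by \eqref{f} and \eqref{mean}, the mean
$\mathcal Q$ of the right hand side of \eqref{two} can be written as
$\mathcal Q=\mathcal Q^0(\zeta)+\mathcal Q^1$, where
\begin{equation}\label{Q}
\begin{gathered}
\mathcal Q^0(\zeta)=cp\,2^{-q}h^2m^p\sum_j\xi_je^{-\sigma_j/\mu}
(\varphi_1^q\varphi_2)(s-s_j)\cos(\sigma_j\theta),\\
\|\mathcal Q^0\|_*\leq Ch^2m^p,\qquad\|\mathcal Q^1\|_*\leq CP\eta\,h^2m^p .
\end{gathered}
\end{equation}
Here the terms of \eqref{two} which are linear in $V$ have norm at most
$Ch^2\|V\|_*$, and have been included in $\mathcal Q^1$.

Define new values of the unknowns by
\begin{align*}
\tau_n^+&=\tau_n-\nu_n+\kappa_n^2+z_n,&
z_n^+&=\frac{\nu_n}{A_n[\Phi_n,\Phi_n]}
\int_0^P\mathcal G_{\sigma(n),n}\Phi_n\,ds,\\
W^+_{\sigma,n}&=R_\kappa\mathcal G_{\sigma,n}\quad(n\geq1),&
V^+&=\Pi X_0+sh\,\Pi X_1+\int_0^s(s-s')\mathcal Q(s')\,ds',
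\end{align*}
and define $\zeta^+$ by the equations, for $0\leq\sigma\leq M$,
\begin{equation}\label{moments}
\int_0^P\big(\mathcal Q^0(\zeta^+)+\mathcal Q^1\big)_\sigma\,ds
=-h\hat X_1(\sigma),\qquad
\int_0^Ps\,\big(\mathcal Q^0(\zeta^+)+\mathcal Q^1\big)_\sigma\,ds
=\hat X_0(\sigma).
\end{equation}
The weights $(1,-2,1)$ on three equally spaced cells contribute to neither
integral. So, after division by a constant multiple of
$h^2m^pe^{-\sigma/\mu}$, \eqref{moments} is a linear system for
$(\zeta^+_{\sigma,1},\zeta^+_{\sigma,2})$ with entries $O(P)$, determinant
$3\Gamma^2$ and right hand side $O(P^3\eta+mh^{-2})$. By Lemma \ref{Gamma} it
is solvable. From \eqref{spec}, \eqref{G} and \eqref{Q} we get
\begin{gather*}
|\tau_n^+-n^2|\leq\tfrac12\eta+CP^2\Lambda^{-1},\qquad
|z_n^+|\leq CP^3\Lambda^{-7/4},\qquad|\zeta^+_{\sigma,i}|\leq CP^4\eta,\\
\|W^+\|_*\leq CP^4\Lambda^{-3/4}m,\qquad\|V^+\|_*\leq CP^2h^2m^p .
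\end{gather*}
Therefore the set \eqref{box} is mapped into itself. The map is continuous. It
is also compact, because the finitely many coefficients of $W^+$ and $V^+$
stay bounded in $H^1(0,P)$. Schauder's theorem provides a fixed point.

At the fixed point $\nu_n=\kappa_n^2+z_n$. Hence $R_\kappa$ is the true
inverse, except on $\Phi_n$ when $\kappa=\kappa_n$, and that remaining
component of \eqref{high} is the equation $z_n=z_n^+$. We also have
$V''=\mathcal Q$, and \eqref{moments} is the last line of \eqref{bc}. Thus
\eqref{two} and \eqref{bc} hold, and $\U$ is smooth.

\smallskip
\noindent{\em Step 4. Estimate for $\W$ near the end points.}
Let $Z_i=|\W(i)|_*$, and let $N_i(\W)$ be the sum which defines $|\W|_*$, with
the modulus of each coefficient replaced by its supremum on $[i,i+1]$. A
coefficient $w$ of $\W$ solves $-w''=\kappa^2\alpha w+r$. By \eqref{G}, the
weighted sum of the integrals $\int_i^{i+1}|r|$ is at most $Ch^2N_i(\W)$. The
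Dirichlet Green function of $[i,i+1]$ is bounded by $1$, and by $h$ on
$\supp\alpha$. Hence $N_i(\W)\leq Z_i+Z_{i+1}+CK^2Hh\,N_i(\W)$. Using the
equation again, we obtain
\begin{equation}\label{local}
N_i(\W)\leq2(Z_i+Z_{i+1}),\qquad N_i(\W')\leq CK^2H(Z_i+Z_{i+1}).
\end{equation}
Let $i$ be heavy, and test the equation for $w$ with $(1-|s-i|)_+$. The left
side gives $2w(i)-w(i-1)-w(i+1)$. The term $\kappa^2\alpha w$ gives
$\kappa^2Hw(i)$, up to $CK^2Hh\sup_{[i-1,i+1]}(|w|+|w'|)$. Summing with the
weights and using $\kappa^2\geq1/4$, we find
\[
(H/4-2)Z_i\leq Z_{i-1}+Z_{i+1}+CK^4H^2h\,(Z_{i-1}+Z_i+Z_{i+1}),
\]
so that $4Z_i\leq Z_{i-1}+Z_{i+1}$. The points $1,\dots,J$ are heavy and
$Z_0=0$. By induction, $Z_i\leq Z_{i+1}/3$ for $i\leq J$. The same argument
applies at the other end, and \eqref{local} yields
\begin{equation}\label{ends}
|\W'(0)|_*+|\W'(P)|_*\leq CK^2H\,3^{-J}m .
\end{equation}

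\smallskip
\noindent{\em Step 5. The exact solution.}
Put $\tilde U(y,\theta)=\U(y/h,\theta,\Lambda\theta)$. For all $(\sigma,n)$ we
have
\[
|\sigma+n\Lambda|/\Lambda^2\leq\tfrac12\big(|\sigma|/\mu+|n|/J\big).
\]
Together with \eqref{local}, this gives
$\|\tilde U[y]\|_{\Lambda^2}\leq\Lambda^{3/2}m\leq\frac12m^{1/2}$. It also
shows that $\tilde U$ solves \eqref{profile} up to a source, coming from
$(1-\Pi)F(\U)$, of norm at most $e^{-K/2J}\leq e^{-\mu^6}$. By \eqref{bc}, the
data $\tilde U[0]-X$ and $\tilde U[\delta(\mu)]$ contain only the terms
estimated in \eqref{ends} and modes $|\sigma|>M$ of $X$ or $V$. Their norms
$\|\cdot\|_{\Lambda^2}$ are thus at most $e^{-\mu^2/2}$. By Lemma \ref{stab},
the solution with $U[0]=\tilde U[0]$ stays within $C_0e^{\mu^5-\mu^6}$ of
$\tilde U$, and also within $\frac12m^{1/2}$, since the source carries a
further factor $Cm^p$. This proves \eqref{b}.
\end{proof}

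\subsection{Conclusion of Theorem \ref{th1}}\label{sec:end1}

We apply Proposition \ref{step1} alternately to the right and to the left. Let
\[
\mu_k=4^{k!},\qquad\Lambda_k=\mu_{k+1}^{1/2}=\mu_k^{(k+1)/2},\qquad
m_k=\mu_{k+1}^{-k},
\]
and let $k_0$ be large. Put $y_{k_0-2}=y_{k_0-1}=0$ and
$y_k=y_{k-2}+(-1)^k\delta(\mu_k)$ for $k\geq k_0$. Denote by $I_k$ the segment
from $y_{k-2}$ to $y_k$, and by $\mathcal J_k$ the segment from $y_{k-1}$ to
$y_k$. Then $\mathcal J_k=\mathcal J_{k-1}\cup I_k$, and the union
$\mathcal J$ of the $\mathcal J_k$ is an open interval with closure in
$]-\varepsilon,\varepsilon[$.

Set $\gamma_0(y_k)=\mu_{k+3}^{-2}$ for $k\geq k_0-1$. On each $I_k$, join the
two end values by a rescaled copy of a fixed smooth monotone step, constant
near its ends. Then $0<\gamma_0\leq\Lambda_k^{-4}$ on $I_k$, and
$\mathcal V(\gamma_0,I_k)\leq4\log\mu_{k+3}\leq\mu_k$.

We start on $\mathcal J_{k_0-1}=\{0\}$ with
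$U^{k_0-1}[0]=(\frac16e^{-\mu_{k_0-1}}\cos\theta,0)$. For $k\geq k_0$ we
construct $\gamma$ on $I_k$ and a solution $U^k$ of \eqref{profile} on
$\mathcal J_k$ such that
\begin{equation}\label{ind}
\begin{gathered}
\sup_{I_k}\|U^k[y]\|_{\mu_{k+1}}\leq m_k^{1/2},\qquad
\|U^k[y_k]\|_{\mu_{k+1}}\leq e^{-\mu_k},\\
\sup_{\mathcal J_{k-1}}\|U^k[y]-U^{k-1}[y]\|_{\mu_{k+1}}\leq e^{-\mu_k/2}.
\end{gathered}
\end{equation}
If this has been done up to $k-1$, then $X=U^{k-1}[y_{k-2}]$ satisfies
\[
\|X\|_{\mu_k}\leq e^{-\mu_{k-2}}+e^{-\mu_{k-1}/2}\leq m_k^{p+1},
\]
because $\log(1/m_k)=k\,(k+1)!\log4=o(\mu_{k-2})$. Apply Proposition
\ref{step1} on $I_k$ with $(\mu_k,\Lambda_k,m_k)$, reversing $y$ when $k$ is
odd. It gives $\gamma$ and $U^k$ on $I_k$, and the first line of \eqref{ind}.
The data $U^k[y_{k-2}]$ differ from $X$ by at most $e^{-\mu_k}$, while
$\mathcal V(\gamma,\mathcal J_{k-1})\leq\sum_{l<k}\mu_l^5\leq\mu_k/4$. So
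Lemma \ref{stab}, with $\tilde U=U^{k-1}$, continues $U^k$ backwards through
$\mathcal J_{k-1}$ and gives the second line.

On $I_k$ we have $|\gamma^{(j)}|\leq C_j\mu_k^{B(j+1)-k-1}$, which tends to
zero for each $j$. Hence $\gamma$, extended by zero, is smooth on $\R$. By
\eqref{ind}, the $U^k$ converge on $\mathcal J$ to a solution $U$, and on
$I_k\times\T$
\[
|\partial_\theta^jU|+|\partial_\theta^jU_y|\leq
C_j\Big(\mu_{k+1}^{\,j-k/2}+\sum_{l>k}\mu_{l+1}^je^{-\mu_l/2}\Big)
\longrightarrow0\qquad(k\to\infty).
\]
Thus $U$, extended by zero, belongs to $C^1(\R;C^\infty(\T))$ and solves
\eqref{profile} on $\R\times\T$. The equation then shows that $U$ is smooth.
The same bounds make $\|\gamma\|_{C^N}+\|U\|_{C^N}$ tend to zero as
$k_0\to\infty$. Finally, $U(0,\cdot)$ differs from
$\frac16e^{-\mu_{k_0-1}}\cos\theta$ by at most $2e^{-\mu_{k_0}/2}$, so it is
not constant. The assertion on the energy follows from \eqref{energy}.\qed

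\subsection{Oscillations along a light ray}

We turn to Theorem \ref{th2}. The auxiliary notation of the preceding
subsections is no longer in use.

\smallskip
\noindent{\bf Coordinates.}
In case (i), prolong the geodesic to $[-t_0,T+t_0]$, with $t_0>0$ so small
that there are still no conjugate points. Let $x^0=x(-t_0)$, and let
$\mathbf v\neq0$ be a vector orthogonal to $\dot x(-t_0)$. For small $\tau$,
and for $(t,x)$ in a thin tube around the ray with
$-t_0/2\leq t\leq T+t_0/2$, there is a unique geodesic from
$\exp_{x^0}(\tau\mathbf v)$ to $x$ close to the given one. Its length $S_\tau$
is smooth, locally independent of $t$, and satisfies $|\nabla S_\tau|=1$. For
$\tau=0$, let $z'\in\R^{d-1}$ be the component of its initial unit velocity
orthogonal to $\dot x(-t_0)$. Then $t$ and $z=(S_0-t-t_0,z')$ are coordinates
on a tube $\{|z|\leq2r\}$, which we take inside the given neighborhood for
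$0\leq t\leq T$. In these coordinates the vector field
$Z=\partial_t+\nabla S_0$ is the derivative in $t$ at fixed $z$.

Put $\dot S=\partial_\tau S_\tau|_{\tau=0}$ and
$\vartheta=-\partial_\tau^2S_\tau|_{\tau=0}$. By the first variation formula,
$\dot S=-\mathbf v\cdot z'$. Differentiating $|\nabla S_\tau|^2=1$ twice, we
find
\[
Z\vartheta=|\nabla\dot S|^2>0 .
\]
So $(\vartheta,z)$ are also coordinates. Taking $\mathbf v$ small, we may
suppose that $|\vartheta|\leq1$.

In case (ii) we take $S_\tau=x_1\cos(\omega\tau)+x_2\sin(\omega\tau)$, with
$\omega>0$ small, and $z=(x_1-t,x_2,\dots,x_d)$. The same properties hold,
with $\dot S=\omega x_2$, for any $r$. We regard the tube as lying over a
large flat torus $\M$. In both cases it suffices to find a solution with
\begin{equation}\label{goal}
\{|z|=r\}\subset\supp u\subset\{|z|\leq r\}.
\end{equation}

To {\em extend} a function given for $0\leq t\leq T$ will mean to apply
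Seeley's operator \cite{See} in $t$, at fixed $z$, followed by a fixed cut-off
in $]-t_0/2,T+t_0/2[$. This extension is linear and bounded in every $C^k$.

\smallskip
\noindent{\bf Profiles.}
For large $\Lambda$ consider the two phases
$\psi_\pm=\Lambda^2(S_{\pm1/\Lambda}-t)$. A {\em profile} is a smooth function
$U(t,x,\phi_+,\phi_-)$, with $\phi\in\T^2$. We write $\overline U$ for its
mean in $\phi$, and $\widetilde U=U-\overline U$. Let $\Box_\Lambda$ be the
operator on profiles which corresponds to $\Box$, by the chain rule, under the
substitution $\phi_\pm=\psi_\pm$. Both phases solve the eikonal equation, and
the coefficient of $\partial_{\phi_+}\partial_{\phi_-}$ is
$\Lambda^4|\nabla S_{1/\Lambda}-\nabla S_{-1/\Lambda}|^2
=4\Lambda^2Z\vartheta+O(1)$. Therefore
\begin{equation}\label{expansion}
\begin{gathered}
\Box_\Lambda=-\Lambda^2\mathcal T+\Lambda\mathcal E,\\
\mathcal T=(2Z+\Delta_\M S_0)(\partial_{\phi_+}+\partial_{\phi_-})
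-4(Z\vartheta)\,\partial_{\phi_+}\partial_{\phi_-}.
\end{gathered}
\end{equation}
Here $\mathcal E$ is a differential operator of order two, whose coefficients
are independent of $\phi$ and bounded in every $C^k$, uniformly in $\Lambda$.
On profiles independent of $\phi$ we have $\Box_\Lambda=\Box$. Fix a smooth
$\varrho>0$ with $(2Z+\Delta_\M S_0)\varrho=0$. In the coordinates
$(\vartheta,z)$,
\begin{equation}\label{T}
\mathcal T\big(\varrho A\,e^{in\cdot\phi}\big)=2\varrho\,(Z\vartheta)
\big[i(n_++n_-)\partial_\vartheta A+2n_+n_-A\big]e^{in\cdot\phi}.
\end{equation}
In particular $\mathcal T$ annihilates the three families
\begin{equation}\label{kernel}
\varrho A(z)e^{ij\phi_+},\qquad\varrho A(z)e^{ij\phi_-},\qquad
\varrho A(z)e^{ij(\phi_++\phi_-+\vartheta)} .
\end{equation}
The point is that the third, multiplied by the conjugates of the first two,
contains the slow factor $e^{ij\vartheta}$, which varies along the rays. This
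allows us to produce an arbitrary source.

Given a large $\mu$, we write $U=\mathcal O(\epsilon)$ if
\[
|\partial_{t,x}^\alpha\partial_\phi^\beta U|\leq
C_{\alpha\beta}\,\epsilon\,\mu^{|\alpha|+2|\beta|}
\qquad\text{for all }\alpha,\beta\text{ and }0\leq t\leq T,
\]
with constants independent of $\mu$. These bounds multiply under products, and
$\mathcal O(1)$ is stable under composition with smooth functions.

\begin{lemma}\label{inverse}
On real profiles of mean zero supported in $\{|z|<2r\}$, the operator
$\mathcal T$ has a linear right inverse $\mathcal T^{-1}$. It acts separately
on each Fourier mode and on each ray $z=\mathrm{const}$, and it maps
$\mathcal O(\epsilon)$ into $\mathcal O(\mu^4\epsilon)$.
\end{lemma}

\begin{proof}
We use \eqref{T}. If $n_++n_-=0$, we divide by the nonzero integer $2n_+n_-$.
Otherwise we have to solve $\partial_\vartheta A-i\lambda A=G$ with
$\lambda\in\R$. We extend $G$ and take
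$A=\int_0^2e^{i\lambda\vartheta'}G(\vartheta-\vartheta',z)\,d\vartheta'$. This
is bounded in every $C^k$, uniformly in $\lambda$. The derivatives of order
$k$ of the $n$-th coefficient are then at most
$C_{k,N}\,\epsilon\mu^k(1+|n|/\mu^2)^{-N}$ for every $N$. It remains to sum
over $n\in\mathbb Z^2$.
\end{proof}

\subsection{Cancellation of the error}

For $r/2\leq\rho\leq r$ put $\Omega_i=\{|z|\leq\rho+i/\mu\}$. All cut-offs
between these sets are built from one fixed step function of $\mu(|z|-\rho)$,
so they are $\mathcal O(1)$.

We shall need a smoothing operator. Fix a real Schwartz function on $\R^{1+d}$
whose Fourier transform is $1$ near the origin. Given $v$ supported in
$\Omega_4$ and $\mu'\geq\mu$, extend $v$, convolve it in $(t,z)$ with this
kernel at scale $1/\mu'$, and multiply by a cut-off equal to $1$ on $\Omega_4$
and supported in $\Omega_5$. The result $\mathcal S_{\mu'}v$ satisfies
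\begin{equation}\label{smooth}
\|\mathcal S_{\mu'}v\|_{C^k}\leq L_k\,\mu'^{\,k}\|v\|_{C^0},\qquad
\|\mathcal S_{\mu'}v-v\|_{C^2}\leq C_k\,\mu'^{-k}\|v\|_{C^{k+2}},
\end{equation}
with constants which are fixed from now on. A smooth function $u$ on
$[0,T]\times\M$ is a {\em $(\mu,s,\rho)$-approximation} if
\[
\supp u\subset\{|z|\leq\rho\},\qquad\|u\|_{C^k}\leq L_k\mu^k\ \text{ for all }k,
\qquad|\Box u+f(u)|\leq\mu^{-s}.
\]

\begin{proposition}\label{step2}
There is $B=B(p,d)\geq3$ with the following property. Let $s\geq8pB$, let
$\mu\geq\mu_*(s)$ be large enough, and put $m=\mu^{-s/4p}$. If $u$ is a
$(\mu,s,\rho)$-approximation with $r/2\leq\rho\leq r$ and $|u|\leq1/2$, then
there is a $(\mu^{6B},s+1,\rho+5/\mu)$-approximation $u^+$ such that
\[
|u^+-u|\leq\mu^3m .
\]
Moreover, every point $(t,z)$ with $|z|=\rho+2/\mu$ is within $1/\mu$ of a
point where $|u^+|\geq m$.
\end{proposition}

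\begin{proof}
Let $\Lambda=\mu^B$, so that $m\leq\Lambda^{-2}$. In the factors $\mu^C$ below
the exponent depends only on $p$ and $d$, and $B$ is chosen larger than four
times all these exponents. The constants implicit in $\mathcal O$ may depend
on $s$ and on the number of corrections performed, but not on $\mu$, $\rho$ or
$u$. Interpolation between $C^0$ and $C^{2k}$ gives
\begin{equation}\label{R}
\Box u+f(u)=\mathcal O(\mu^{1-s/2})=\mathcal O(m^p\Lambda^{-1}).
\end{equation}

A profile is called {\em odd} if it changes sign under
$\phi\mapsto\phi+(\pi,\pi)$. It is called {\em admissible} if it is real,
supported in $\Omega_4$, independent of $\phi$ on $\Omega_0$, and odd outside
$\Omega_3$. The mean of an admissible profile is supported in $\Omega_3$.
Since $f$ is odd, the operator $\mathcal R(U)=\Box_\Lambda U+f(U)$ preserves
admissibility.

\smallskip
\noindent{\em Step 1. The leading oscillation.}
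Let $\chi(z)$ be supported in $\Omega_4\setminus\Omega_0$ and equal to $1$ on
$\Omega_3\setminus\Omega_1$. Set
\[
D=\sum_{j\ {\rm odd},\ |j|\leq\mu^2}\big(e^{ij\phi_+}+e^{ij\phi_-}\big),\qquad
\mathcal P=m\varrho\chi D,\qquad Q=cp\,\mathcal P^{p-1}.
\]
The profile $\mathcal P=\mathcal O(\mu^2m)$ is odd, and
$\mathcal T\mathcal P=0$. For each $\ell\geq2$ we shall find an admissible
$U=u+\mathcal P+V+W$, with $V=\overline V$ and $\overline W=0$, such that, for
$\epsilon=\Lambda^{-\ell/4}$,
\begin{equation}\label{hyp}
\begin{gathered}
V=\mathcal O(\mu^Cm^p),\qquad W=\mathcal O(\mu^Cm\Lambda^{-1/2}),\\
\overline{\mathcal R(U)}=\mathcal O(m^p\epsilon),\qquad
\widetilde{\mathcal R(U)}=\mathcal O(\Lambda^2m\epsilon).
\end{gathered}
\end{equation}
For $\ell=2$ take $V=W=0$. The supports of $u$ and $\mathcal P$ are disjoint,
so $\mathcal R(U)$ is the sum of \eqref{R} and of the odd profile
$\Lambda\mathcal E\mathcal P+f(\mathcal P)=\mathcal O(\mu^C\Lambda m)$. Thus
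\eqref{hyp} holds.

\smallskip
\noindent{\em Step 2. Three corrections.}
Assume \eqref{hyp} for some $\ell$. The oscillating error is corrected by
\[
w_1=\Lambda^{-2}\mathcal T^{-1}\widetilde{\mathcal R(U)}
=\mathcal O(\mu^Cm\epsilon),
\]
which is admissible and vanishes on $\Omega_0$. The function
$G_1=\overline{\mathcal R(U)}+\overline{Qw_1}$ is
$\mathcal O(\mu^Cm^p\epsilon)$, and is supported in $\Omega_3$ because $Qw_1$
is admissible.

Next we move $G_1$ into the region where $\chi=1$. Let $v_0$ solve
$(\Box+f'(u))v_0=-G_1$ on $[0,T]\times\M$ with zero initial data. Since
$f'(u)=\mathcal O(1)$, multiplication by $f'(u)$ is bounded, uniformly in
$\mu$, for the norms $\sum_{j\leq k}\mu^{-j}\|\cdot\|_{H^j(\M)}$. The energy
inequality in these norms, Sobolev's inequality and the equation give
$v_0=\mathcal O(\mu^Cm^p\epsilon)$. Let $v$ be the product of $v_0$ with a
cut-off equal to $1$ on $\Omega_1$ and supported in $\Omega_3$. Then
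\[
G_2=G_1+(\Box+f'(u))v=\mathcal O(\mu^Cm^p\epsilon)
\]
vanishes on $\Omega_1$ and outside $\Omega_3$.

Finally we cancel $G_2$ by resonance. Extend $G_2/(cp\,m^{p-1}\varrho^p)$,
regard it as a function of $(\vartheta,z)$ supported in $|\vartheta|\leq1$,
and continue it antiperiodically under $\vartheta\mapsto\vartheta+\pi$. Its
Fourier series has the form $\sum_{j\ \rm odd}A_j(z)e^{ij\vartheta}$, where
$\chi=1$ on the support of $A_j$ and
\[
|\partial_z^\alpha A_j|\leq
C_{\alpha,N}\,\mu^{C+|\alpha|}\,m\epsilon\,(1+|j|/\mu)^{-N}\quad\text{for all }N.
\]
Since $p-1\geq2$ is even, for odd $|j|\leq\mu^2$ the coefficient $d_j=d_{-j}$
of $e^{ij(\phi_++\phi_-)}$ in $D^{p-1}$ is a positive integer. Put
\[
w_2=-\varrho\sum_{j\ {\rm odd},\ |j|\leq\mu^2}
d_j^{-1}A_j(z)\,e^{ij(\phi_++\phi_-+\vartheta)}=\mathcal O(\mu^Cm\epsilon).
\]
This profile is admissible and vanishes on $\Omega_0$. By \eqref{kernel},
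$\mathcal Tw_2=0$. By construction, $G_2+\overline{Qw_2}$ consists only of the
terms $|j|>\mu^2$ of the series, so it is $\mathcal O(\mu^{-N})$ for every
$N$.

\smallskip
\noindent{\em Step 3. Estimate for the new error.}
Let $w=w_1+w_2$ and $U^+=U+v+w$. We claim that
\begin{equation}\label{taylor}
f(U^+)-f(U)=f'(u)v+(b+Q)w+\mathcal O(\mu^C\Lambda^{-1/2}m^p\epsilon).
\end{equation}
On $\Omega_0$ we have $w=0$ and $U=u+V$, and the remainder is
$\mathcal O(\mu^Cm^{2p}\epsilon)$. Outside $\Omega_0$ we have $u=0$. There, by
\eqref{f} and \eqref{hyp}, the function $f'$ equals
$b+Q+\mathcal O(\mu^C\Lambda^{-1/2}m^{p-1})$ on the segment from $U$ to $U^+$,
and $Qv=\mathcal O(\mu^Cm^{2p-1}\epsilon)$. This proves \eqref{taylor}.

By \eqref{expansion},
$\Box_\Lambda w=-\widetilde{\mathcal R(U)}+\Lambda\mathcal Ew$. Hence
\[
\mathcal R(U^+)=\overline{\mathcal R(U)}+(\Box+f'(u))v
+(\Lambda\mathcal E+b+Q)w+\mathcal O(\mu^C\Lambda^{-1/2}m^p\epsilon).
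\]
As $(\Lambda\mathcal E+b)w$ has mean zero, the mean of the explicit terms is
$G_2+\overline{Qw_2}$. Consequently
\[
\overline{\mathcal R(U^+)}=\mathcal O(\mu^C\Lambda^{-1/2}m^p\epsilon),\qquad
\widetilde{\mathcal R(U^+)}=\mathcal O(\mu^C\Lambda m\epsilon).
\]
Since $\mu^C\leq\Lambda^{1/4}$, this is the second line of \eqref{hyp} for
$\ell+1$. The bounds on $v$ and $w$ were derived from the second line alone,
so the first line holds with exponents independent of $\ell$.

\smallskip
\noindent{\em Step 4. Smoothing.}
Fix $\ell$ with $\ell/4\geq6(s+1)+3$, and let $u'=U(t,x,\psi_+,\psi_-)$. Then
\[
|\Box u'+f(u')|\leq C_s\Lambda^{-6(s+1)-1},\qquad|u'-u|\leq C_s\mu^2m,\qquad
\|u'\|_{C^k}\leq C_{s,k}\Lambda^{3k}.
\]
In particular $|u'|\leq1$. Put $u^+=\mathcal S_{\Lambda^6}u'$. By
\eqref{smooth}, $\|u^+\|_{C^k}\leq L_k\Lambda^{6k}$ for all $k$, and
$\|u^+-u'\|_{C^2}\leq C_{s,N}\Lambda^{-N}$ for every $N$. For $\mu$ large,
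$u^+$ is therefore the required approximation.

At fixed $t$, the map
$z\mapsto\big((\psi_++\psi_-)/2\Lambda^2,\,(\psi_+-\psi_-)/2\Lambda\big)$
converges smoothly, as $\Lambda\to\infty$, to the submersion
$(S_0-t,\dot S)$. So, within a distance $O(1/\Lambda)$ of any point with
$|z|=\rho+2/\mu$, there is a point where $\psi_\pm\in2\pi\mathbb Z$. At that
point $u=0$ and $\mathcal P\geq m\mu^2\min\varrho$, whereas
$|V|+|W|+|u^+-u'|\leq m$. This gives the last assertion.
\end{proof}

\subsection{Conclusion of Theorem \ref{th2}}

Take $s_0=8pB$, a large $\mu_0\geq\mu_*(s_0)$, and
\[
\mu_{j+1}=\mu_j^{6B},\qquad\rho_j=r-5\sum_{i\geq j}\mu_i^{-1}.
\]
Put $s_{j+1}=s_j+1$ if $\mu_{j+1}\geq\mu_*(s_j+1)$, and $s_{j+1}=s_j$
otherwise. Then $\mu_j\geq\mu_*(s_j)$ for all $j$, and $s_j\to\infty$.
Starting from $u_0=0$, Proposition \ref{step2} yields
$(\mu_j,s_j,\rho_j)$-approximations $u_j$ with
\[
|u_{j+1}-u_j|\leq\mu_j^3m_j\leq m_j^{1/2},\qquad m_j=\mu_j^{-s_j/4p}.
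\]
The condition $|u_j|\leq1/2$ is preserved if $\mu_0$ is large. By
interpolation,
\[
\|u_{j+1}-u_j\|_{C^k}\leq C_k\,m_j^{1/4}\mu_j^{6Bk},
\]
which is summable for every $k$ because $s_j\to\infty$. Hence $u_j$ converges
in $C^\infty$ to a solution $u$ of \eqref{nlw} supported in $\{|z|\leq r\}$.

Since $m_{j+1}\leq m_j^{6B}$, we have $|u-u_{j+1}|\leq m_j/2$. By the last
assertion of Proposition \ref{step2}, each point of $\{|z|=r\}$ is a limit of
points where $u\neq0$. This proves \eqref{goal}, and Theorem \ref{th2}
follows.\qed

\subsection{Further Remarks}

The function $U$ of Theorem \ref{th1} also gives a solution on the product of
the band with any closed manifold. Since $]0,1[\,\times\T^{d-1}$ embeds in
$\R^d$, every compact manifold of dimension $d\geq2$ carries a smooth metric
for which the conclusion of that theorem holds.

With $y$ as time, \eqref{profile} is a weakly hyperbolic equation with a
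smooth coefficient depending on time only, and an analytic nonlinearity. Our
solution is smooth, vanishes for $y\leq y_-:=\min\{y;\,(y,\theta)\in\supp U\}$,
and is not analytic at some point of the line $y=y_-$. An example of such a
loss of analyticity was asked for by Spagnolo \cite{Spa}.

Two restrictions should be kept in mind. The metric in Theorem \ref{th1} is
constructed together with the solution and is not analytic; we do not know
whether a permanently undamped solution exists on the round sphere. In Theorem
\ref{th2} the absence of conjugate points keeps the successive layers from
crossing one another, and we do not know whether it is needed.

\end{document}
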